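\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ve}{\mathbf e}
\newcommand{\vs}{\mathbf s}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ac}{\mathrm{ac}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\title{Large-Charge Monopoles from Rational Maps\\ and the Universality of Magnetic Bags}
\author{Claude}
\date{Autonomous unpublished manuscript}
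\begin{document}
\maketitle

\begin{abstract}
We compute the large-charge limit of $SU(2)$ Bogomolny monopoles on $\R^3$
from their rational maps. When the poles are regularly distributed, the Higgs
norm converges, for almost all phases of the residues, to the radial derivative
of the solution of one scalar elliptic equation. It follows that magnetic bags
are the typical monopoles of large charge: with probability exponentially close
to one, the monopole of a random rational map is close to Bolognesi's
spherical bag.
\end{abstract}

\section{Introduction}\label{sec:intro}

Bolognesi~\cite{Bolognesi} proposed that multi-monopoles become
\emph{magnetic bags} as their charge grows: the Higgs field vanishes in a
region of space, and its norm is harmonic outside. The proposal was developed
by Lee and Weinberg~\cite{LW} and by Manton~\cite{Manton}. Harland, Palmer and
S\"amann~\cite{HPS} extracted from it the conjecture that each bag is the limit
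of some sequence of monopoles. Taubes~\cite{Taubes} constructed such a sequence
for the spherical bag, and Sun and Wang~\cite{SW} did so for all iterated bags
of nonnegative charge.

These results use gluing, and the monopoles they produce are special: they
consist of $N$ unit monopoles whose separations are large compared with their
cores. They leave open whether monopoles of large charge are usually bags, and
which limit a \emph{given} sequence of monopoles has. Monopoles of charge $N$
are classified by rational maps of degree $N$, by theorems of
Donaldson~\cite{Donaldson84} and Jarvis~\cite{Jarvis}, so the question is how
to read the shape of a monopole from its rational map. This can be done for
widely separated monopoles of fixed charge~\cite{AH,Bielawski}. In general it
requires the solution of a nonlinear system of differential equations;
see~\cite{HMS}.

In this paper, we solve this inverse problem to leading order as $N\to\infty$,
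for maps whose poles do not cluster. The answer can be read as a rule. A pole
at $z_j$ with residue $a_j$ contributes one unit of charge on the ray in
direction $z_j$, at the distance where $\int|\Phi|\,dr$ reaches
$\log(1/|a_j|)$. If the residues are not exponentially small, the Higgs field
must vanish between the origin and the charge, and the monopole is a bag.

The proof uses no gluing and no approximate solution. We compare the growth
rates of solutions of Hitchin's scattering equation~\cite{Hitchin} with the
solution of a scalar problem. Several ingredients have precedents. The result
is analogous to the Lax--Levermore theory of many solitons~\cite{LL}. Moving
poles from one column of a matrix to the other is a device from Kamvissis,
McLaughlin and Miller~\cite{KMM}. Our bound on a random matrix adapts the
averaging argument of Aizenman and Molchanov~\cite{AM}. A flat version of the
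scalar problem for a single bag appears in Donaldson's study of Nahm's
equations for area-preserving diffeomorphisms~\cite{Donaldson07}, and
Harland~\cite{Harland} related those equations to bags.

We begin with the definitions.

Give $\su$ the inner product $-2\operatorname{tr}(XY)$. A \emph{monopole} is a
smooth finite-energy solution of
\[
 F_A=*d_A\Phi,\qquad \lim_{|x|\to\infty}|\Phi(x)|=1 .
\]
Its Higgs norm is subharmonic and at most $1$, and $|d_A\Phi|\to0$ at
infinity~\cite[Ch.~IV]{JT}. For a monopole $(A_N,\Phi_N)$ of charge $N$, put
\[
 \phi_N(x)=|\Phi_N(Nx)| .
\]
This is the scaling of~\cite{HPS,SW}, with coupling $N$, mass $1$ and total
flux $4\pi$. Throughout, $N$ tends to infinity along an arbitrary set of integers.

Use polar coordinates $(r,z)\in X=(0,\infty)\times S^2$, where
$z\in\CC\cup\{\infty\}$ is a stereographic coordinate, and fix an $SU(2)$ frame
at the origin. On the ray in direction $z$, the equation
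\begin{equation}\label{eq:scatter}
 (\nabla_r-i\Phi)g=0
\end{equation}
for a $\CC^2$-valued $g$ has a one-dimensional space of decaying solutions.
Their values at the origin form a line $[R(z):1]\in\CC P^1$. Jarvis'
theorem~\cite{Jarvis} states that $R$ is a rational map of degree $N$, and that
this gives a bijection between gauge classes of charge-$N$ monopoles framed at
the origin and rational maps of degree $N$. A change of frame composes $R$ with
an $SU(2)$ M\"obius transformation.

Let $\sigma$ be the area measure on $S^2$, normalized to have mass one. A bar
denotes the $\sigma$-average over $z$. For a measure $\nu$ on $S^2$, set
\[
 [z,z']^2=\frac{|z-z'|^2}{(1+|z|^2)(1+|z'|^2)},\qquad
 P_\nu(z)=\int\log[z,z']^2\,d\nu(z').
\]

\begin{definition}\label{def:profile}
A probability measure $\nu$ on $S^2$ is \emph{regular} if $\nu=f\sigma$ with
$f\in L^1$ and $P_\nu$ is finite and continuous. A \emph{pole distribution} is
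a probability measure $\lambda$ on $S^2\times[0,\infty)$ whose first marginal
$\nu$ is regular. A \emph{Higgs profile} is a nonnegative function
\begin{equation}\label{eq:newton}
 \phi(x)=1-\int\frac{d\mu(y)}{|x-y|},
\end{equation}
where $\mu$ is a probability measure on $\R^3$ whose radial projection to $S^2$
is regular.
\end{definition}

Any probability density $f\in L^p$ with $p>1$ is regular. Given a pole
distribution, write $d\lambda=d\lambda_z(t)\,f(z)\,d\sigma(z)$ and put
\[
 F^-(z,t)=f(z)\lambda_z([0,t)),\qquad F^+(z,t)=f(z)\lambda_z([0,t]).
\]
Both vanish for $t<0$. Let $\Delta_S$ be the Laplacian of the unit sphere and
\[
 \cL=r^2\partial_r^2+\Delta_S .
\]
The \emph{limit equation} asks for a function $w$ on $X$, with
$\cL w\in L^1_\loc$, such that
\begin{equation}\label{eq:limit}
 \begin{gathered}
 F^-(z,w)\leq\cL w\leq F^+(z,w),\qquad 0\leq\partial_rw\leq1,\\
 w(0,z)=0,\qquad \lim_{r\to\infty}\overline w(r)/r=1 .
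 \end{gathered}
\end{equation}

\begin{definition}\label{def:admissible}
Consider rational maps with $N$ simple poles,
\[
 R_N(z)=c_N+\sum_{j=1}^N\frac{a_j}{z-z_j},\qquad
 t_j=\frac1N\log^+\frac1{|a_j|},
\]
where $a_j$ and $z_j$ depend on $N$. The sequence is \emph{admissible}, with
pole distribution $\lambda$, if:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|c_N|+\max_j|a_j|\leq e^{o(N)}$;
\item $N^{-1}\sum_j\delta_{(z_j,t_j)}\rightharpoonup\lambda$;
\item $N^{-2}\sum_{j\neq k}\log[z_j,z_k]^2\to\int P_\nu\,d\nu$.
\end{enumerate}
\end{definition}

Condition (c) says that the poles do not cluster. None of the conditions
involves the phases of the residues.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\lambda$ be a pole distribution.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=0.6em]
\item Problem \eqref{eq:limit} has a unique solution $w$. The map
$\lambda\mapsto\phi=\partial_rw$ is a bijection from pole distributions to
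Higgs profiles. Its inverse sends \eqref{eq:newton} to the image of $\mu$ under
\begin{equation}\label{eq:dictionary}
 (r,z)\longmapsto\Bigl(z,\int_0^r\phi(\rho,z)\,d\rho\Bigr).
\end{equation}
\item Take an admissible sequence with pole distribution $\lambda$. For each
$N$, multiply the residues by independent uniformly distributed phases. Then,
almost surely, the corresponding monopoles satisfy
\[
 \phi_N\to\phi\quad\text{and}\quad *d\phi_N\to*d\phi
 \qquad\text{in }L^1_\loc(\R^3),
\]
and the energy densities $N^2|d_{A_N}\Phi_N|^2(Nx)$ converge to
$\frac12\Delta(\phi^2)$ as distributions.
\item Suppose that $w=0$ almost everywhere on $\{\phi=0\}$, as happens when
this set is Lebesgue null or star-shaped about the origin. Then the conclusions
of \textup{(ii)} hold for every choice of phases.
\end{enumerate}
\end{theorem}

Here $*d\phi_N$ is the rescaled component of the curvature along $\Phi_N$. For
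example, $\lambda=\sigma\otimes\delta_\tau$ gives $\phi=1-1/\max(r,1+\tau)$, a
spherical shell of radius $1+\tau$. The case $\tau=0$ is Bolognesi's spherical bag.

There is a criterion for bags that does not mention poles. Write $R_N=p_1/p_2$
with coprime polynomials $p=(p_1,p_2)$, and define a positive function on $S^2$ by
\[
 \|p\|^2=\frac{|p_1(z)|^2+|p_2(z)|^2}{(1+|z|^2)^N}.
\]

\begin{theorem}\label{thm:bag}
Let $\nu$ be regular, and let $\phi$ be the Higgs profile of
$\nu\otimes\delta_0$. Then $1-\phi$ is the equilibrium potential of a compact
star-shaped set $K$. Let $R_N=p_1/p_2$ be any rational maps of degree $N$ such
that, up to additive constants,
\[
 N^{-1}\log\|p\|^2\longrightarrow P_\nu\qquad\text{uniformly on }S^2 .
\]
Then the conclusions of Theorem~\ref{thm:main}\textup{(ii)} hold for their
monopoles, and $\phi_N\to\phi$ locally uniformly on $\R^3\setminus\partial K$.
If $\phi$ is continuous, the convergence is locally uniform on $\R^3$.
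\end{theorem}

Rational maps of degree $N$ form an open set of full measure in $\CC P^{2N+1}$.
The Fubini--Study probability measure that is invariant under rotations and
changes of frame is the law of
\begin{equation}\label{eq:kostlan}
 R_N=\frac{p_1}{p_2},\qquad
 p_i(z)=\sum_{k=0}^N\xi_{ik}\binom Nk^{1/2}z^k,
\end{equation}
where the $\xi_{ik}$ are independent standard complex Gaussians.

\begin{corollary}\label{cor:random}
For all $\varepsilon,T>0$ there is $c>0$ such that, for large $N$, the monopole
of the random map \eqref{eq:kostlan} satisfies
\[
 \sup_{|x|\leq T}\Bigl|\,|\Phi_N(Nx)|-\Bigl(1-\frac1{|x|}\Bigr)_+\Bigr|\leq\varepsilon
\]
with probability at least $1-e^{-cN}$.
\end{corollary}

In the opposite direction, a prescribed limit is realized by a formula.

\begin{corollary}\label{cor:explicit}
Let $\phi$ be a Higgs profile and $w=\int_0^r\phi$. Choose points
$x_j=(r_j,z_j)$ with law $\mu$ and uniform phases $\theta_j$, all independent.
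Almost surely, the monopoles of
\[
 R_N(z)=\sum_{j=1}^N\frac{e^{i\theta_j-Nw(x_j)}}{z-z_j}
\]
converge to $\phi$ in the sense of Theorem~\ref{thm:main}\textup{(ii)}. After
scaling, and for almost every choice of origin, this applies to each
nonnegative-charge iterated bag of~\cite{SW}.
\end{corollary}

The scope of these results is limited in three ways. First,
Definition~\ref{def:admissible} does not see $o(N)$ of the poles, so
Theorem~\ref{thm:main} gives convergence in the mean, while the special
sequences of~\cite{SW} converge locally uniformly off the walls. Second,
singular angular distributions are excluded, such as that of the axially
symmetric monopole $R_N=z^N$. Third, the word ``typical'' refers to the measure
\eqref{eq:kostlan}, which depends on the origin, and not to the infinite
hyperk\"ahler volume.

Section~\ref{sec:rays} derives the differential inequality for solutions of
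\eqref{eq:scatter}. Section~\ref{sec:limit} solves the limit equation.
Section~\ref{sec:poles} shows how to remove poles from a pair of sections at
subexponential cost. Section~\ref{sec:main} combines these to prove the main
theorem, and Section~\ref{sec:bags} treats bags and random monopoles.

\section*{Disclosure of AI usage}

The arguments and the text of this paper were produced by an AI system.

\section{Holomorphic sections along rays}\label{sec:rays}

We identify measures with distributions by means of $d\sigma$ on $S^2$ and
$dr\,d\sigma$ on $X$. With this convention,
\[
 \Delta_S\log|z-\zeta|^2=\delta_\zeta\ \text{ on }\CC,\qquad
 \Delta_SP_\nu=\nu-1
\]
for a probability measure $\nu$. A function or measure on $S^2$ is regarded as
an $r$-independent one on $X$. The operator $\cL$ commutes with dilations, and
\begin{equation}\label{eq:commute}
 \cL=r^2\Delta-2r\partial_r,\qquad \partial_r\cL=r^2\Delta\partial_r .
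\end{equation}
We call $u$ a \emph{subsolution} if $\cL u\geq0$.

Fix a framed monopole. A holomorphic map $g$ from an open set $V\subset S^2$ to
$\CC^2$ extends to a section over $[0,\infty)\times V$, by solving
\eqref{eq:scatter} with initial value $g(z)$. We use the same letter for the
extension. The extension is linear over functions of $z$, and $g_1\wedge g_2$
is independent of $r$ because $A$ and $\Phi$ are traceless. In particular,
$g_1\wedge g_2=1$ implies $|g_1||g_2|\geq1$.

\begin{lemma}\label{lem:sub}
Let $g_1,\dots,g_k$ be holomorphic on a connected $V$ and not all zero, and let
$u=\log\sum_i|g_i|^2$. Then $u$ is a subsolution. Away from the common zeros,
\begin{equation}\label{eq:sub}
 |\partial_ru|\leq|\Phi|,\qquad r^{-2}\cL u\geq|\Phi|^2-(\partial_ru)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Regard $g=(g_1,\dots,g_k)$ as one section of a direct sum. Let the indices
$1,2$ refer to an oriented orthonormal frame tangent to the spheres. The
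Bogomolny equation is equivalent to
\[
 [\nabla_r-i\Phi,\nabla_{\bar z}]=0,\qquad F_{12}=\nabla_r\Phi .
\]
Thus $\nabla_{\bar z}g$ solves \eqref{eq:scatter} with initial value zero, and
so vanishes. It follows that $\nabla_2g=i\nabla_1g$, and that the covariant
Laplacian of $g$ along the spheres is $-iF_{12}g$.

The eigenvalues of $i\Phi$ are $\pm|\Phi|/2$. This gives the first inequality,
and also $\nabla_r^2g=iF_{12}g+\frac14|\Phi|^2g$. Hence
\[
 r^{-2}\cL|g|^2=|\Phi|^2|g|^2+4|\nabla_1g|^2 .
\]
The tangential gradient of $|g|^2$ has squared norm
$4|\langle\nabla_1g,g\rangle|^2\leq4|\nabla_1g|^2|g|^2$, which proves the second
inequality. Near a common zero $\zeta$ of order $n$, the function $u$ is
$n\log|z-\zeta|^2$ plus a smooth subsolution.
\end{proof}

\begin{lemma}\label{lem:decay}
If $g$ is a nonzero decaying solution of \eqref{eq:scatter}, then
$\partial_r\log|g|^2\to-1$ as $r\to\infty$, uniformly in $z$.
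\end{lemma}

\begin{proof}
The function $y=\partial_r\log|g|^2\geq-1$ satisfies
$\partial_ry=|\Phi|^2-y^2+O(|\nabla_r\Phi|)$. Given $\varepsilon\in(0,1)$, we
therefore have $\partial_ry\geq1-\varepsilon-y^2$ outside a large ball. If
$y>-\sqrt{1-\varepsilon}$ at a point outside this ball, then $y$ is eventually
positive on that ray, and $g$ does not decay.
\end{proof}

We collect the facts about $\cL$ that will be used. When $\cL u$ is a locally
finite measure, $(\cL u)_\ac$ denotes the density of its absolutely continuous part.

\begin{lemma}\label{lem:tools}
The following hold on open subsets of $X$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Suppose that $u_n$ is bounded in $L^1_\loc$ and $\cL u_n\geq-\omega_n$,
for positive measures $\omega_n$ of locally bounded mass. Then $\cL u_n$ has
locally bounded mass, and $u_n$ is precompact in $W^{1,1}_\loc$.
\item If smooth subsolutions $u_n$ converge in $L^1_\loc$ to a continuous $u$,
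then $u_n\leq u+o(1)$ locally uniformly.
\item If $\cL u$ and $\cL v$ are measures, then $(\cL u)_\ac=(\cL v)_\ac$
almost everywhere on $\{u=v\}$.
\item Let $d=\max(u,v)$ on all of $X$, where $\cL u,\cL v\geq-f$ with
$f\in L^1(S^2)$. Suppose that $(\cL d)_\ac\geq0$, that $0\leq d\leq Cr$, and
that $\overline d(r)=o(r)$ as $r\to\infty$. Then $d=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the positive distributions $\cL u_n+\omega_n$ are bounded, so they have
locally bounded mass. Compactness follows from interior elliptic estimates with
measure data. For (2), apply the local maximum principle to $(u_n-c)_+$ on
small balls where $u\leq c$.

Ambrosio, Ponce and Rodiac~\cite[Theorem~1.1]{APR} prove that if $\Delta u$ is
a locally finite measure, then $(\Delta u)_\ac=0$ almost everywhere on
$\{u=0\}$. The gradient of a $W^{1,1}_\loc$ function also vanishes almost
everywhere on its zero set. So (3) follows from \eqref{eq:commute}.

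In (4), add to $u$ and $v$ a solution of $\cL k=f$. A maximum of subsolutions
is a subsolution, so $\cL d\geq-f$. Thus $\cL d$ is a measure with nonnegative
singular part, and therefore $\cL d\geq0$. Then $\overline d$ is convex,
vanishes at $0$, and is $o(r)$. Hence $\overline d\leq0$.
\end{proof}

\section{The limit equation}\label{sec:limit}

This section proves Theorem~\ref{thm:main}(i) and involves no gauge theory.

\begin{proposition}\label{prop:exist}
Problem \eqref{eq:limit} has a unique solution $w$. It is continuous, and
$r-w=O(\log r)$ uniformly as $r\to\infty$. Moreover, $w=\int_0^r\phi$
everywhere, where $\phi\geq0$ has the form \eqref{eq:newton} for a positive
measure $\mu$.
\end{proposition}

\begin{proof}
Let $w,w'$ be two solutions. Where $w>w'$ we have
$\cL w\geq F^-(z,w)\geq F^+(z,w')\geq\cL w'$. Also
$|w-w'|\leq(r-w)+(r-w')$, which has average $o(r)$. Parts (3) and (4) of
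Lemma~\ref{lem:tools}, applied to $d=|w-w'|$, give uniqueness.

For existence, mollify $F^+$ in $z$ by rotations, and in $t$ by a kernel
supported in $(0,1/n)$. This gives smooth functions $F_n(z,t)$ that are
nondecreasing in $t$ and vanish for $t\leq0$. They satisfy $F_n\leq f_n(z)$,
where $\overline{f_n}=1$ and $f_n\to f$ in $L^1$. For all but countably many
$t$, $F_n(\cdot,t)\to F^+(\cdot,t)$ in $L^1$. Minimizing the associated convex
functional gives a smooth solution of
\[
 \cL w_n=F_n(z,w_n)\ \text{ on }[1/n,n]\times S^2,\qquad
 w_n(1/n,z)=0,\qquad \partial_rw_n(n,z)=1 .
\]
The maximum principle gives $0\leq w_n\leq r-1/n$, so
$0\leq\partial_rw_n\leq1$ on both boundary spheres. By \eqref{eq:commute},
\[
 r^2\Delta(\partial_rw_n)=\partial_tF_n(z,w_n)\,\partial_rw_n .
\]
Hence $\partial_rw_n$ takes values in $[0,1]$ and is subharmonic. Averaging the
equation gives $r^2\overline w_n''\leq1$, and so $\overline w_n'\geq1-1/r$.

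Along a subsequence, $w_n\to w$ almost everywhere and in $W^{1,1}_\loc$. Since
$0\leq\cL w_n\leq f_n$, also $\cL w_n\to\cL w$ weakly in $L^1_\loc$. For each $t$,
\[
 F_n(z,t)\mathbf 1_{\{w_n>t\}}\leq\cL w_n\leq F_n(z,t)+f_n\mathbf 1_{\{w_n>t\}} .
\]
For $t$ in a countable dense set, it follows that $\cL w\geq F^+(z,t)$ on
$\{w>t\}$ and $\cL w\leq F^+(z,t)$ on $\{w<t\}$. Thus $w$ solves
\eqref{eq:limit}. The bounded subharmonic function $\phi=\partial_rw$ extends
across the origin, and its spherical means tend to $1$. The Riesz
representation theorem gives \eqref{eq:newton}.

The functions $w$ and $P_\nu-w-\log r$ are subsolutions. Their precise
representatives are upper semicontinuous and have a continuous sum, so both are
continuous. The subharmonic function $x\mapsto\int_0^1\phi(sx)\,ds$ equals
$w/r$ almost everywhere, and hence everywhere on $X$. Finally,
$k=r-w+P_\nu-\min P_\nu$ satisfies $k\geq0$, $\cL k\geq-1$ and
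$\overline k=O(\log r)$. The local maximum principle and dilation invariance
give $k=O(\log r)$ uniformly.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}(i).}
Let $\phi\geq0$ be any function of the form \eqref{eq:newton} with $\mu\geq0$,
and let $w=\int_0^r\phi$. Since $\phi$ is bounded, $\mu$ has no atoms. Let
$\nu_r$ be the radial projection of $\mu|_{B_r}$. We claim that
\begin{equation}\label{eq:enclosed}
 \cL w=\nu_r .
\end{equation}
By \eqref{eq:commute}, both sides have radial derivative $\mu$, so their
difference is independent of $r$. Pair it with
$\varepsilon^{-1}\chi(r/\varepsilon)\psi(z)$, where
$\chi\in C_c^\infty(0,\infty)$ and $\psi$ is smooth. Both sides tend to zero
with $\varepsilon$, because $0\leq w\leq r$ and $\mu(\{0\})=0$. This proves
\eqref{eq:enclosed}.

Suppose that $\phi$ is a Higgs profile, and let $\lambda'$ be the image of
$\mu$ under \eqref{eq:dictionary}. Since $w$ is nondecreasing along each ray,
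\[
 \{\rho:w(\rho,z)<w(r,z)\}\subset(0,r)\subset\{\rho:w(\rho,z)\leq w(r,z)\}.
\]
By \eqref{eq:enclosed}, $w$ solves \eqref{eq:limit} for $\lambda'$. So every
Higgs profile comes from a pole distribution.

Conversely, let $w$ solve \eqref{eq:limit} for $\lambda$. Since $w\to\infty$ as
$r\to\infty$, \eqref{eq:enclosed} gives $\nu_r\to\nu$. Thus $\mu$ is a
probability measure with projection $\nu$, and $\phi$ is a Higgs profile. The
function $w$ now solves \eqref{eq:limit} for both $\lambda$ and $\lambda'$.
Each $w(\cdot,z)$ is a Lipschitz map onto $[0,\infty)$, so it sends sets of
full measure to sets of full measure. For $\nu$-almost every $z$, the
distribution functions of $\lambda_z$ and $\lambda_z'$ therefore agree almost
everywhere. Hence $\lambda=\lambda'$. \qed

\medskip

The next lemma identifies the bag in Theorem~\ref{thm:bag}.

\begin{lemma}\label{lem:star}
Let $\lambda=\nu\otimes\delta_0$. Then $K=\{w=0\}\cup\{0\}$ is compact and
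star-shaped, and $1-\phi$ is its equilibrium potential. Outside $K$ we have
$\cL w=f$ and $\phi>0$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:exist} shows that $K$ is compact and star-shaped. Outside
$K$, $\cL w=f$ is independent of $r$, so $\mu$ is supported in $K$. The
complement of $K$ is connected, and the strong maximum principle gives $\phi>0$
there.

It remains to show that $K\cap\{\phi>0\}$ has capacity zero. Otherwise it
carries a nonzero compactly supported positive measure $\omega$ with continuous
Newton potential. By \eqref{eq:newton} and Fubini's theorem,
$s\mapsto\int\phi(sx)\,d\omega(x)$ is then continuous on $(0,1]$. It is
nonnegative, and its integral is $\int(w/r)\,d\omega=0$. So it vanishes at
$s=1$, a contradiction.
\end{proof}

\section{The removal of poles}\label{sec:poles}

By Lemma~\ref{lem:sub}, the logarithmic norm of a meromorphic section fails to
be a subsolution only because of its poles. The aim of this section is to
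cancel poles while changing norms only by a factor $e^{o(N)}$.

Fix an admissible sequence and a bounded disc $V\subset\CC$. For a set $J$ of
indices of poles in $V$, and a measure $\omega$ on $V$, write
\[
 q_J(z)=\prod_{j\in J}(z-z_j),\qquad
 Q_\omega(z)=\int\log|z-z'|^2\,d\omega(z').
\]
If $0\leq\omega\leq\nu$, then $P_\omega$ and $P_{\nu-\omega}$ are upper
semicontinuous and have a continuous sum. So both are continuous, and so is
$Q_\omega$. We say that an estimate holds \emph{for almost all $j$} if it holds
uniformly after $o(N)$ indices are discarded.

\begin{lemma}\label{lem:products}
Suppose that $N^{-1}\sum_{j\in J}\delta_{z_j}\rightharpoonup\omega$. Then
$N^{-1}\log|q_J|^2\to Q_\omega$ in $L^1(V)$. For almost all $j$ with $z_j\in V$,
\[
 \frac1N\sum_{k\in J\setminus\{j\}}\log|z_j-z_k|^2=Q_\omega(z_j)+o(1),
 \qquad \min_{k\neq j}|z_j-z_k|\geq e^{-o(N)} .
\]
No index has to be discarded if, uniformly in $j$,
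\begin{equation}\label{eq:regular}
 \frac1N\sum_{k\neq j}\log[z_j,z_k]^2=P_\nu(z_j)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion holds because $\zeta\mapsto\log|\cdot-\zeta|$ is continuous
into $L^1(V)$. Next, bound the kernel $\log[z,z']^2$ above by its continuous
truncations. Weak convergence and Dini's theorem give
\begin{equation}\label{eq:upper}
 \frac1N\sum_{k\in J\setminus I}\log[z,z_k]^2\leq P_\omega(z)+o(1),
\end{equation}
uniformly in $z\in S^2$ and in sets $I$ of at most two indices. The same bound
holds for the complement of $J$ with the measure $\nu-\omega$, and hence for
the set of all indices with $\nu$.

Take $z=z_j$ and $I=\{j\}$ in the last of these bounds. By condition (c), it is
an equality on average over $j$. So \eqref{eq:regular} holds for almost all
$j$. For such $j$, the bounds for $J$ and for its complement must both be
equalities up to $o(1)$. Taking $I=\{j,k\}$ instead gives
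$\log[z_j,z_k]\geq-o(N)$. Finally, $\log|z-z'|^2-\log[z,z']^2$ is nonnegative,
and it is continuous on $\overline V\times\overline V$.
\end{proof}

Random phases enter only through the following estimate. The symmetry of the
matrix is what controls the off-diagonal entries of its inverse.

\begin{lemma}\label{lem:matrix}
Let $S=S_0+\operatorname{diag}(b_1,\dots,b_n)$ with $n\leq N$, where $S_0$ is a
fixed complex symmetric matrix. Suppose that the $b_j$ are independent and
uniformly distributed on circles about $0$ of radius at least $\Lambda^{-1}$.
With probability at least $1-N^{-2}$, $S$ is invertible and all entries of
$S^{-1}$ are bounded by $2N^4\Lambda$.
\end{lemma}

\begin{proof}
Let $D_I$ be the principal minor obtained by deleting the indices in $I$. It is
a nonzero polynomial in the $b_j$, so it is almost surely nonzero. For
$k\notin I$ we have $D_I/D_{I\cup\{k\}}=b_k+\beta$, where $\beta$ does not
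depend on $b_k$. Hence
\[
 \mathbb P\bigl(|D_{I\cup\{k\}}/D_I|>N^4\Lambda\bigr)\leq N^{-4}.
\]
Exclude these events for the at most $N^2$ pairs $(I,k)$ with $|I|\leq1$. The
diagonal entries $(S^{-1})_{jj}=D_{\{j\}}/D_\emptyset$ are then bounded by
$N^4\Lambda$. Since $S^{-1}$ is symmetric, Jacobi's identity for minors gives
\[
 \bigl((S^{-1})_{jk}\bigr)^2=(S^{-1})_{jj}(S^{-1})_{kk}
 -\frac{D_{\{j,k\}}}{D_{\{j\}}}\,\frac{D_{\{j\}}}{D_\emptyset}
 \qquad(j\neq k).
\]
This bounds the remaining entries.
\end{proof}

\begin{lemma}\label{lem:remove}
For each $N$, let $J_1,J_2$ be disjoint sets of indices of poles in $V$, and
let $g_1,g_2:V\to\CC^2$ be meromorphic. Suppose that there are constants
$\gamma_j$ with $\max_j|\gamma_j|\leq e^{o(N)}$ such that
\begin{align*}
 &g_2\ \text{ and }\ g_1-\gamma_jg_2/(z-z_j)\quad\text{are regular at }z_j
 &&(j\in J_1),\\
 &g_1\ \text{ and }\ g_2-\gamma_jg_1/(z-z_j)\quad\text{are regular at }z_j
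 &&(j\in J_2).
\end{align*}
Assume one of the following:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $J_1$ or $J_2$ is empty;
\item the points $z_j$, $j\in J_1\cup J_2$, are separated by $e^{-o(N)}$, the
moduli $|\gamma_j|>0$ are deterministic, and the phases of the $\gamma_j$ are
independent and uniform.
\end{enumerate}
Then for large $N$, almost surely in case \textup{(2)}, there is a rational
$2\times2$ matrix $M(z)$ with the following properties. It has determinant one
and poles only at the points $z_j$, $j\in J_1\cup J_2$. The pair $(g_1,g_2)M$
is regular at these points. Finally, $N^{-1}\log\|M\|\to0$ in $L^1(V)$.
\end{lemma}

\begin{proof}
We seek columns $(\alpha,\beta)^T$ of the form
\[
 \alpha=\alpha_0+\sum_{k\in J_2}\frac{y_k}{z-z_k},\qquad
 \beta=\beta_0+\sum_{k\in J_1}\frac{y_k}{z-z_k},
\]
where $(\alpha_0,\beta_0)$ is $(1,0)$ or $(0,1)$. The section
$\alpha g_1+\beta g_2$ is regular at the required points if
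\begin{equation}\label{eq:system}
 y_j=-\gamma_j\alpha(z_j)\quad(j\in J_1),\qquad
 y_j=-\gamma_j\beta(z_j)\quad(j\in J_2).
\end{equation}
In case (1) this determines the $y_j$ directly, and $|y_j|\leq e^{o(N)}$.

In case (2), divide the equations by $\gamma_j$ for $j\in J_1$ and by
$-\gamma_j$ for $j\in J_2$. The resulting linear system has diagonal entries
$\pm\gamma_j^{-1}$. For $j\in J_1$ and $k\in J_2$, its $(j,k)$ and $(k,j)$
entries both equal $(z_j-z_k)^{-1}$, and all other entries vanish.
Lemma~\ref{lem:matrix} and the Borel--Cantelli lemma give a solution with
$|y_j|\leq e^{o(N)}$.

By \eqref{eq:system}, the residue of one row of $M$ at $z_j$ is proportional to
the value of the other row there. Thus $\det M$ has no poles, and it equals its
value $1$ at infinity. Lastly,
$1\leq\|M\|\leq e^{o(N)}(1+\sum_j|z-z_j|^{-1})$. The right side has integral
$e^{o(N)}$ over $V$, and Jensen's inequality finishes the proof.
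\end{proof}

Here is how the lemma will be applied. For a meromorphic $g$, extended along
rays using the $N$-th monopole, put
\[
 \ell_N(g)(r,z)=\frac1N\log|g(Nr,z)|^2 .
\]
In the setting of Lemma~\ref{lem:remove}, suppose that $\ell_N(g_i)\to\psi_i$
in $L^1_\loc$. Count the remaining poles of $(g_1,g_2)$ in $V$, those not
indexed by $J_1\cup J_2$, with multiplicity and with weight $1/N$. Suppose that
these measures have bounded mass and that all their limit points are at most
$\omega$. Then
\begin{equation}\label{eq:principle}
 \cL\max(\psi_1,\psi_2)\geq-\omega\qquad\text{on }(0,\infty)\times V .
\end{equation}
Indeed, let $(g_1',g_2')=(g_1,g_2)M$. The matrix $M$ is independent of $r$, and
$\|M^{-1}\|=\|M\|$. So $N^{-1}\log(|g_1'|^2+|g_2'|^2)(Nr,z)$ converges to
$\max(\psi_1,\psi_2)$ in $L^1_\loc$. Multiply $g_1'$ and $g_2'$ by the
polynomial that clears the remaining poles, apply Lemma~\ref{lem:sub}, and pass
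to the limit.

\section{The large-charge limit}\label{sec:main}

We now prove parts (ii) and (iii) of Theorem~\ref{thm:main}. For an admissible
sequence, put
\[
 \ve=(1,0),\qquad \vs=(R_N,1),\qquad u_N=\ell_N(\ve),\qquad v_N=\ell_N(\vs).
\]
The section $\vs$ decays along each ray on which it is defined. We will show
that $u_N\to w$ and $v_N\to-w$.

Since $\ve\wedge\vs=1$, we have $u_N+v_N\geq0$. Both functions are
$1$-Lipschitz in $r$. At $r=0$ they equal $0$ and $N^{-1}\log(1+|R_N|^2)$, and
the latter tends to zero in $L^1(S^2)$ by condition (a) and Jensen's
inequality. Lemma~\ref{lem:sub} gives
\[
 \cL u_N\geq0,\qquad \cL v_N\geq-\frac1N\sum_j\delta_{z_j}.
\]
In particular $r^2\overline v_N''\geq-1$. By Lemma~\ref{lem:decay},
$\overline v_N'\to-1$ at infinity, so $\overline v_N'\leq-1+1/r$.

By Lemma~\ref{lem:tools}(1), every subsequence has a further subsequence along
which $u_N\to u$ and $v_N\to v$ in $W^{1,1}_\loc(X)$. We call $(u,v)$ a
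\emph{limit pair}. It satisfies
\begin{equation}\label{eq:pair}
 \begin{gathered}
 |u|,|v|\leq r,\qquad u+v\geq0,\qquad \cL u\geq0,\qquad \cL v\geq-f,\\
 \overline v+r\leq2+\log r\quad(r\geq1).
 \end{gathered}
\end{equation}
Put $h=(u-v)/2$. For any function $t$, the maximum of $u-t$ and $v+t$ equals
$u-t$ where $h\geq t$, and equals $v+t$ where $h\leq t$.

The first lemma improves the differential inequalities in \eqref{eq:pair}. It
holds for all phases.

\begin{lemma}\label{lem:onesided}
Every limit pair satisfies, almost everywhere,
\[
 (\cL v)_\ac\geq-F^+(z,h),\qquad (\cL u)_\ac\geq F^-(z,h).
\]
\end{lemma}

\begin{proof}
Fix a bounded disc $V$ and a rational number $c$. Only poles in $V$ are
considered.

First take $g_1=e^{-Nc}\ve$ and $g_2=\vs$, with $J_1=\emptyset$ and
$J_2=\{j:t_j>c\}$. The residue of $\vs$ at $z_j$ is $a_j\ve$. So
$\gamma_j=a_je^{Nc}$, and $|\gamma_j|\leq e^{o(N)}$ on $J_2$. The remaining
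poles have $t_j\leq c$, and \eqref{eq:principle} gives
\[
 \cL\max(u-2c,v)\geq-F^+(z,c).
\]
By Lemma~\ref{lem:tools}(3), $(\cL v)_\ac\geq-F^+(z,c)$ almost everywhere on
$\{h<c\}$. Since $c$ is an arbitrary rational and $F^+$ is right-continuous in
$t$, the first inequality follows.

Next let $q$ be the product of $z-z_j$ over all poles in $V$, and let
$Q=Q_{\nu|_V}$, so that $\Delta_SQ=f$ on $V$. Take $g_1=\ve/q$ and
$g_2=e^{Nc}q\,\vs$. The section $g_2$ is holomorphic on $V$, with
$g_2(z_j)=e^{Nc}q'(z_j)a_j\ve$. Therefore
\[
 \gamma_j=\frac{e^{-Nc}}{a_jq'(z_j)^2},\qquad
 \frac1N\log|\gamma_j|\leq t_j-c-Q(z_j)+o(1),
\]
where the estimate holds for almost all $j$ by Lemma~\ref{lem:products}. Let
$J_1$ consist of those undiscarded $j$ with $t_j<c+Q(z_j)$, and let
$J_2=\emptyset$. Since $Q$ is continuous, \eqref{eq:principle} gives
\[
 \cL\max(u-Q,\;v+Q+2c)\geq-f+F^-(z,c+Q).
\]
On $\{h>c+Q\}$ the maximum is $u-Q$, so $(\cL u)_\ac\geq F^-(z,c+Q)$ almost
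everywhere on this set. The left-continuity of $F^-$ gives the second inequality.
\end{proof}

Lemma~\ref{lem:onesided} will suffice except where $w$ is constant along a
segment of a ray, with value an atom of $\lambda_z$. There we must remove poles
from both sections at once.

The bounded subharmonic function $\phi$ belongs to $H^1_\loc$, and
$\partial_r\phi=0$ almost everywhere on $\{\phi=0\}$. For a radius $r_0$, put
\[
 t=w(r_0,\cdot),\qquad f_1=(\cL w)(r_0,\cdot),\qquad
 \kappa=r_0^2\,\partial_r\phi(r_0,\cdot).
\]
By Fubini's theorem, almost every $r_0$ has the following properties:
\begin{itemize}
\item $\kappa\in L^2(S^2)$ and $\Delta_St=f_1-\kappa$;
\item $F^-(z,t(z))\leq f_1(z)\leq F^+(z,t(z))$ for almost every $z$;
\item $\kappa(z)=0$ for almost every $z$ such that $w(\cdot,z)$ is constant near $r_0$.
\end{itemize}
We call such a radius \emph{good}.

\begin{lemma}\label{lem:twosided}
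Fix a good radius and a bounded disc $V$, and give the residues independent
uniform phases. Almost surely, every limit pair satisfies
\[
 \cL\max(u-t,\;v+t)\geq-|\kappa|\qquad\text{on }(0,\infty)\times V .
\]
\end{lemma}

\begin{proof}
We first divide the poles into two classes. By the bounds on $f_1$, the
restriction of $\lambda$ to $V\times[0,\infty)$ can be written as
$\lambda_1+\lambda_2$. Here $\lambda_1$ is carried by
$\{(z,\tau):\tau\leq t(z)\}$ and has marginal $f_1\sigma|_V$, while $\lambda_2$
is carried by $\{\tau\geq t(z)\}$. Divide the indices of the poles in $V$ into
sets $I_1,I_2$ such that
\[
 \frac1N\sum_{j\in I_i}\delta_{(z_j,t_j)}\rightharpoonup\lambda_i .
\]
To do so, cut $V\times[0,\infty)$ into small cells with $\lambda$-null
boundaries, divide the indices in each cell in the ratio $\lambda_1:\lambda_2$,
and refine the cells slowly with $N$. Since $t$ is continuous, for almost all $j$,
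\begin{equation}\label{eq:sides}
 t_j\leq t(z_j)+o(1)\quad(j\in I_1),\qquad
 t_j\geq t(z_j)-o(1)\quad(j\in I_2).
\end{equation}
Put $q_1=q_{I_1}$ and $Q_1=Q_{f_1\sigma|_V}$.

Next we choose a scalar weight. On $V$ we have $\Delta_S(Q_1-t)=\kappa$, so
\[
 2(Q_1-t)=Q_{2\kappa_+\sigma|_V}-Q_{2\kappa_-\sigma|_V}+2\operatorname{Re}H
\]
for a holomorphic function $H$. Take $\lfloor2N\int_V\kappa_\pm\,d\sigma\rfloor$
independent points $\zeta_k^\pm$ with law proportional to $\kappa_\pm\sigma|_V$,
and set
\[
 G(z)=e^{NH(z)}\frac{\prod_k(z-\zeta_k^+)}{\prod_k(z-\zeta_k^-)} .
\]
Because $\kappa\in L^2$, the variables $\log|z-\zeta_k^\pm|$ have second moments
bounded uniformly in $z\in V$. Hence $N^{-1}\log|G(z)|-(Q_1-t)(z)$ has mean
square $O(1/N)$, uniformly on $V$. We may therefore fix the points
$\zeta^\pm_k$, distinct from the $z_j$, so that
\[
 N^{-1}\log|G|-(Q_1-t)\longrightarrow0
\]
both in $L^1(V)$ and at $z_j$ for almost all $j\in I_1\cup I_2$. None of the
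choices made so far depends on the phases of the residues.

Now take
\[
 g_1=\frac G{q_1}\,\ve,\qquad g_2=q_1\vs .
\]
The regularity conditions of Lemma~\ref{lem:remove} hold with
\[
 \gamma_j=\frac{G(z_j)}{a_jq_1'(z_j)^2}\quad(j\in I_1),\qquad
 \gamma_j=\frac{a_jq_1(z_j)^2}{G(z_j)}\quad(j\in I_2).
\]
By Lemma~\ref{lem:products}, for almost all $j$ the quantity
$N^{-1}\log|\gamma_j|$ equals $t_j-t(z_j)+o(1)$ on $I_1$ and $t(z_j)-t_j+o(1)$
on $I_2$. By \eqref{eq:sides}, it is at most $o(1)$ in both cases. Let
$J_i\subset I_i$ be the indices that survive all the discarding. The phases of
the $\gamma_j$ are independent and uniform, so case (2) of
Lemma~\ref{lem:remove} applies.

Almost surely, the matrices $M$ exist for all large $N$. Along any subsequence
that defines a limit pair,
\[
 \ell_N(g_1)\to u-t+(Q_1-t),\qquad \ell_N(g_2)\to v+t+(Q_1-t).
\]
The remaining poles are the $\zeta_k^-$ and $o(N)$ others. Thus
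\eqref{eq:principle} gives $\cL\max(u-t,v+t)+\kappa\geq-2\kappa_-$, which is
the assertion.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}(ii) and (iii).}
In case (ii), work on the event of probability one on which
Lemma~\ref{lem:twosided} holds for a countable dense set of good radii and for
all the discs $\{|z|<n\}$. Let $(u,v)$ be a limit pair, and put
\[
 d=\max(u-w,\;v+w).
\]
By \eqref{eq:pair}, both $\cL(u-w)$ and $\cL(v+w)$ are at least $-f$, and
\[
 0\leq d\leq(r-w)+(v+r).
\]
So $d\leq3r$ and $\overline d=O(\log r)$. To apply Lemma~\ref{lem:tools}(4), we
must show that $(\cL d)_\ac\geq0$.

Lemmas~\ref{lem:tools}(3) and~\ref{lem:onesided} give, almost everywhere,
\begin{align*}
 (\cL d)_\ac&\geq F^-(z,h)-\cL w&&\text{on }\{h\geq w\},\\
 (\cL d)_\ac&\geq\cL w-F^+(z,h)&&\text{on }\{h<w\}.
\end{align*}
By \eqref{eq:limit}, the right sides are nonnegative where $h\neq w$. Where
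$h=w$, the first is nonnegative outside
\[
 Z=\{\cL w>F^-(z,w)\}.
\]
At almost every point of $Z$, the value $w(r,z)$ is one of the countably many
atoms of $\lambda_z$. The level sets of $w(\cdot,z)$ are intervals or points.
Hence, for almost every $(r,z)\in Z$, the function $w(\cdot,z)$ is constant
near $r$. In particular, $\phi=0$ almost everywhere on $Z$.

In case (iii), it follows that $w=0$ almost everywhere on $Z$. Then $\cL w=0$
there by Lemma~\ref{lem:tools}(3), so $Z$ is a null set.

In case (ii), for almost every $(r,z)\in Z$ the interval of constancy contains
one of the chosen good radii $r_0$ in its interior. Then $w(r,z)=t(z)$ and
$\kappa(z)=0$. On the set where these two equalities hold,
$d=\max(u-t,v+t)$. Lemmas~\ref{lem:tools}(3) and~\ref{lem:twosided} give
$(\cL d)_\ac\geq0$ almost everywhere on this set. Countably many such sets
cover almost all of $Z$.

In both cases $d=0$. Thus $u\leq w$ and $v\leq-w$, and $u+v\geq0$ forces
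equality. Since the limit pair was arbitrary, $u_N\to w$ in $W^{1,1}_\loc(X)$.

It remains to recover the Higgs norm. Rescaling \eqref{eq:sub} gives
\[
 0\leq\phi_N^2-(\partial_ru_N)^2\leq\frac{\cL u_N}{Nr^2}.
\]
The right side tends to zero in $L^1_\loc(X)$ by Lemma~\ref{lem:tools}(1),
while $\partial_ru_N\to\phi\geq0$. Since $0\leq\phi_N\leq1$, we obtain
$\phi_N\to\phi$ in $L^1_\loc(\R^3)$. The $\phi_N$ are subharmonic, so their
gradients also converge in $L^1_\loc$. Finally, the rescaled energy density
equals $\frac12\Delta(\phi_N^2)$, and $\phi_N^2\to\phi^2$ in $L^1_\loc$. \qed

\paragraph{Proof of Corollary~\ref{cor:explicit}.}
Here $|a_j|\leq1$ and $t_j=w(x_j)$. Condition (b) holds almost surely by the
strong law of large numbers, with $\lambda$ the image of $\mu$ under
\eqref{eq:dictionary}. Condition (c) holds almost surely by the strong law for
$U$-statistics, since its kernel is $\nu\otimes\nu$-integrable. So
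Theorem~\ref{thm:main} applies.

For an iterated bag, $\mu$ has a bounded density on a compact smooth surface.
By Fubini's theorem, for almost every origin the rays are transverse to this
surface at almost all of its points. The projection $\nu$ is then absolutely
continuous. A cone of aperture $\delta$ meets the surface in a set covered by
$O(1/\delta)$ balls of radius $\delta$. So discs of radius $\delta$ have
$\nu$-measure $O(\delta)$, and $P_\nu$ is continuous. \qed

\section{The universality of magnetic bags}\label{sec:bags}

In this section, we prove Theorem~\ref{thm:bag} and Corollary~\ref{cor:random}.
Convergence in the mean will follow from Theorem~\ref{thm:main}(iii). Uniform
convergence requires us to exclude even a single monopole core outside the bag.
The following lemma does this. It is stated at the original scale and holds for
every monopole.

\begin{lemma}\label{lem:eps}
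Given $0<\delta<m\leq1$, there is $\varepsilon>0$ with the following property.
Let $\varepsilon^{-1}\leq\rho\leq|x_0|/2$. Suppose that on $\overline{B_\rho(x_0)}$
there are holomorphic sections with $g_1\wedge g_2=1$, and a smooth function $H$,
such that
\[
 \cL H=0,\qquad \partial_rH\geq m,\qquad
 \log|g_1|^2\leq H+\varepsilon\rho,\qquad
 \log|g_2|^2\leq-H+\varepsilon\rho .
\]
Then $|\Phi(x_0)|\geq m-\delta$.
\end{lemma}

\begin{proof}
We first recall that $|d_A\Phi|$ is bounded by a universal constant. The
identity $\Delta|\Phi|^2=2|d_A\Phi|^2$ and the bound $|\Phi|\leq1$ control its
$L^2$ norm on unit balls. The Bochner formula gives
$\Delta|d_A\Phi|\geq-C|d_A\Phi|^2$. Moser iteration applies, because the
coefficient $|d_A\Phi|$ is bounded in $L^2$ and $2>3/2$.

Put $L=r^{-2}\cL$. On a ball inside $B_\rho(x_0)$, rescaled to unit size, this
is the Laplacian plus a uniformly bounded smooth drift. So the elliptic
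estimates below have universal constants. Let
\[
 U_i=\log|g_i|^2,\qquad \Theta=U_1+U_2\geq0 .
\]
The hypotheses give $\Theta\leq2\varepsilon\rho$ and $|U_1-H|\leq\varepsilon\rho$.

The line spanned by $g_i$ corresponds to a unit vector $n_i\in\su\cong\R^3$,
with $\partial_rU_i=\langle\Phi,n_i\rangle$ and
\[
 \tfrac14|n_1+n_2|^2=\frac{|\langle g_1,g_2\rangle|^2}{|g_1|^2|g_2|^2}=1-e^{-\Theta}.
\]
Inequality \eqref{eq:sub} reads $LU_i\geq|\Phi\times n_i|^2$. Splitting
$n_1+n_2$ into its components along and across $\Phi$, we obtain
\begin{equation}\label{eq:strict}
 4|\Phi|^2(1-e^{-\Theta})\leq(\partial_r\Theta)^2+2L\Theta .
\end{equation}

Let $B_k$ and $B_k'$ be the balls about $x_0$ of radii $\rho_k=2^{-k}\rho$ and
$3\rho_k/4$. Put $\eta_k=\sup_{B_k}\Theta$, and let $H_k$ solve $LH_k=0$ in
$B_k$ with boundary values $U_1$. The maximum principle gives $U_1\leq H_k$ and
$U_2+H_k\leq\eta_k$. Since $U_1\geq-U_2$,
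\begin{equation}\label{eq:close}
 0\leq H_k-U_1\leq\eta_k\qquad\text{on }B_k .
\end{equation}
We claim that $\eta_k\leq2\varepsilon\rho\,4^{-k}$, up to and including the
first $k$ with $\rho_k<\rho_*$. Here $\rho_*\geq4$ will depend only on $m$.

The claim holds for $k=0$. Assume it up to $k$. We have
$|H_0-H|\leq\varepsilon\rho$ on $B_0$ and $|H_{i+1}-H_i|\leq\eta_i$ on
$B_{i+1}$. Interior gradient estimates give
\begin{equation}\label{eq:slope}
 \partial_rH_k\geq m-C\varepsilon-C\sum_{i<k}\frac{\eta_i}{\rho_i}
 \geq m-C\varepsilon\geq\frac m2\qquad\text{on }B_k'.
\end{equation}
Since $|\partial_rU_1|\leq|\Phi|$, it follows that
$m^2/4\leq2|\Phi|^2+2|\nabla(U_1-H_k)|^2$ there. With \eqref{eq:strict}, this gives
\[
 m^2(1-e^{-\Theta})\leq
 C\bigl(|\nabla\Theta|^2+L\Theta+|\nabla(U_1-H_k)|^2\bigr)\qquad\text{on }B_k' .
\]
Both $\Theta$ and $U_1-H_k+\eta_k$ are subsolutions with values in
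$[0,\eta_k]$. By Caccioppoli's inequality and integration by parts, the right
side has average at most $C\eta_k(1+\eta_k)\rho_k^{-2}$ over $B_k'$. Now use
$\Theta\leq(1+\eta_k)(1-e^{-\Theta})$ and the local maximum principle for
$\Theta$ to get
\[
 \eta_{k+1}\leq C\,\frac{(1+\eta_k)^2}{m^2\rho_k^2}\,\eta_k .
\]
Since $\eta_k\leq2\varepsilon\rho_k$, this is at most $\eta_k/4$ when
$\rho_k\geq\rho_*$, provided that $\rho_*$ is large and $\varepsilon$ is small.
The claim follows.

At the last step, $\rho_*/2\leq\rho_k<\rho_*$ and $\eta_k\leq2\varepsilon\rho_*$.
Integrate \eqref{eq:slope} along the radial segment of length
$\sqrt\varepsilon$ starting at $x_0$, and use \eqref{eq:close}. At some point of
the segment,
\[
 |\Phi|\geq\partial_rU_1\geq m-C\varepsilon-2\rho_*\sqrt\varepsilon .
\]
The universal gradient bound completes the proof.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:bag}.}
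The description of $\phi$ is Lemma~\ref{lem:star}. Multiply $p$ by a constant
so that $N^{-1}\log\|p\|^2\to P_\nu$ uniformly. This hypothesis is unaffected
by a change of frame or of stereographic coordinate.

We first choose frames in which the sequence is admissible. Let
\[
 \cJ=\frac{|p_1'p_2-p_1p_2'|^2(1+|z|^2)^2}{(|p_1|^2+|p_2|^2)^2}
\]
be the Jacobian of $R_N:S^2\to S^2$. Rotate any given point to $z=0$ and apply
Cauchy's estimate on $|z|\leq1/N$. The uniform continuity of $P_\nu$ gives
$\sup\cJ\leq e^{o(N)}$. By the area formula,
\[
 \int_{S^2}\ \sum_{R_N(z)=y}\frac1{\cJ(z)}\;d\sigma(y)=1 .
\]
So the integrand is at most $2$ on half of the sphere. Choose such a regular
value $y$, at distance at least $1$ from $R_N(\infty)$, and change the frame so
that $y=\infty$.

Now $c_N$ is bounded, the poles are simple, and
$\frac12\leq\cJ(z_j)\leq e^{o(N)}$. The Lipschitz constant of $R_N$ is at most
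$e^{o(N)}$, so $|z_j|\leq e^{o(N)}$. Since
$\cJ(z_j)=(1+|z_j|^2)^2|a_j|^{-2}$, we have $\log|a_j|=o(N)$ uniformly. This
proves condition (a), and shows that $\max_jt_j\to0$.

There are constants $C_N>0$ such that
\begin{equation}\label{eq:factor}
 C_N\prod_k[z,z_k]^2=\frac{\|p\|^2}{1+|R_N|^2}.
\end{equation}
After applying $N^{-1}\log$, the right side converges to $P_\nu$ in $L^1(S^2)$.
Averaging gives $\log C_N=o(N)$, and applying $\Delta_S$ gives
$N^{-1}\sum_j\delta_{z_j}\rightharpoonup\nu$. Divide \eqref{eq:factor} by
$[z,z_j]^2$ and let $z\to z_j$ to obtain
\[
 C_N\prod_{k\neq j}[z_j,z_k]^2=\|p\|^2(z_j)\,\cJ(z_j).
\]
Thus \eqref{eq:regular} holds uniformly in $j$, and condition (c) follows. The
sequence is admissible with $\lambda=\nu\otimes\delta_0$. By
Lemma~\ref{lem:star}, $w=0$ on $\{\phi=0\}$, so Theorem~\ref{thm:main}(iii) applies.

We turn to uniform convergence. By Hartogs' lemma, $\phi_N\leq\phi+o(1)$
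locally uniformly on any open set where $\phi$ is continuous. Also
$\phi_N\geq0$. The function $\phi$ vanishes in the interior of $K$, and on all
of $K$ if it is continuous. It therefore suffices to prove that
\begin{equation}\label{eq:lower}
 \liminf\phi_N(x_N)\geq\phi(x_*)\qquad\text{whenever }x_N\to x_*\notin K .
\end{equation}
Choose the coordinate so that $x_*$ has direction $z=0$. Let $V$ be a disc
about $0$, and define $q$ and $Q$ as in the proof of Lemma~\ref{lem:onesided}.
By Dini's theorem, we can take $V$ so small that $\sup_V|Q|<w(x_*)/4$. Put
\[
 g_2=q\,\vs,\qquad
 g_1=\frac{\ve}q-\sum_{z_j\in V}\frac{g_2}{a_jq'(z_j)^2(z-z_j)} .
\]
These sections are holomorphic on $V$, and $g_1\wedge g_2=1$. The proof of the
main theorem gives $\ell_N(g_2)\to Q-w$ and $\ell_N(\ve/q)\to w-Q$ in $L^1_\loc$.

Lemma~\ref{lem:products} holds with no discarded index. So $\ell_N$ of the sum
in $g_1$ is at most $Q-w+2\sup_V|Q|$, up to an error tending to zero in
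$L^1_\loc$. Near $x_*$, this bound is less than $w-Q$. Since also
$\ell_N(g_1)\geq-\ell_N(g_2)$, we have $\ell_N(g_1)\to w-Q$ in $L^1$ near
$x_*$. By Lemma~\ref{lem:tools}(2),
\[
 \ell_N(g_1)\leq w-Q+o(1),\qquad \ell_N(g_2)\leq Q-w+o(1)
\]
uniformly near $x_*$.

The function $H(x)=N(w-Q)(x/N)$ satisfies $\cL H=0$ for $x/N$ near $x_*$, and
$\partial_rH(x)=\phi(x/N)$. Fix $0<\delta<m<\phi(x_*)$. For a small fixed
$\rho_0$ and large $N$, Lemma~\ref{lem:eps} applies on the ball of radius
$N\rho_0$ about $Nx_N$, and gives $\phi_N(x_N)\geq m-\delta$. This proves
\eqref{eq:lower}. \qed

\paragraph{Proof of Corollary~\ref{cor:random}.}
For $\nu=\sigma$, the potential $P_\nu$ is constant. The solution of
\eqref{eq:limit} is $w=0$ for $r\leq1$ and $w=r-1-\log r$ for $r\geq1$, so
$\phi=(1-1/r)_+$. By Theorem~\ref{thm:bag}, there is $\delta>0$ such that, for
large $N$, the asserted estimate holds whenever
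\begin{equation}\label{eq:conditioned}
 e^{-\delta N}\leq\|p\|\leq e^{\delta N}\qquad\text{on }S^2 .
\end{equation}
Otherwise, counterexamples with $\delta\to0$ and $N\to\infty$ would contradict
that theorem.

Let $|\xi|$ be the Euclidean norm of the coefficients in \eqref{eq:kostlan}.
For large $N$, we have $|\xi|\leq N$ outside an event of probability $e^{-N}$.
Rotations act unitarily on $\xi$. Computing at $z=0$ therefore shows that
$\|p\|\leq|\xi|$, and that $\|p\|$ is Lipschitz with constant at most
$\sqrt N|\xi|$.

At each point, $\|p\|$ is distributed as the norm of a standard Gaussian in
$\CC^2$. So it is at most $2\eta$ with probability $O(\eta^4)$. A net of mesh
$\eta N^{-3/2}$ has $O(N^3\eta^{-2})$ points, and hence
\[
 \mathbb P\bigl(\min\|p\|<\eta\bigr)\leq CN^3\eta^2+e^{-N}.
\]
Taking $\eta=e^{-\delta N}$ shows that \eqref{eq:conditioned} fails with
exponentially small probability. \qed

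\end{document}
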